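\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\V}{\mathbb V}
\newcommand{\Lb}{\mathbb L}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Mf}{\mathfrak M}
\newcommand{\xb}{\mathbf x}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\PGL}{\mathsf{PGL}}
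\newcommand{\PU}{\mathsf{PU}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[]{An open image theorem for nonabelian theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hitchin connection on rank two theta functions of level $p-2$ attaches a projective $\ell$-adic Galois representation to every curve of genus $g\geq2$ over a number field. Let $p$ be a large prime and $\ell$ a primitive root modulo $p$. We prove that, outside a fixed proper closed subset of $M_g$, this representation has open image in a projective unitary group for all but finitely many curves of bounded degree. A bound on the local degrees at $\ell$ suffices. We also prove the corresponding finiteness of isogeny classes, and we compute the Hodge--Tate weights.
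\end{abstract}
\maketitle

\section{Introduction}

This paper proves an analog of Serre's open image theorem for spaces of nonabelian theta functions. Since these spaces are usually studied over $\C$, we begin by explaining how Galois representations arise from them and what one should expect.

\paragraph{\bf Open image theorems} The first cohomology of a curve of genus $g$ forms a local system on the moduli space $M_g$. The Galois group acts on its $\ell$-adic stalk at any curve over a number field, and the monodromy of the local system gives an upper bound for the image. In genus one, Serre \cite{Serre} showed that the bound is attained up to finite index unless the curve has complex multiplication. In particular, there are only finitely many exceptions of bounded degree. Cadoret and Tamagawa \cite{CT} extended this finiteness to every $\ell$-adic local system with semisimple geometric monodromy group over a \emph{one-dimensional} base. Over a base of higher dimension, Hilbert's irreducibility theorem shows that the exceptional rational points form a thin set. A thin set can be Zariski dense, however, whereas the exceptional points of bounded degree are expected not to be.

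\paragraph{\bf The Hitchin connection} The spaces of nonabelian theta functions of a given level also form a projective local system on $M_g$. The connection is due to Hitchin \cite{Hitchin}. Biswas, Mukhopadhyay and Wentworth \cite{BMW} constructed it for parabolic $G$-bundles, including curves of genus zero and one. It agrees with the connection on conformal blocks \cite{Laszlo,BMW2}, and for $\SL_2$ its monodromy is the quantum representation of the mapping class group \cite{AU}.

Take $G=\SL_2$ and level $p-2$, where $p\geq7$ is prime. The projective local system is then a tensor product \cite{BHMV}. One factor has rank $2^g$ and finite monodromy. The other, which we call $\V$, is the $\mathsf{SO}_3$ quantum representation. Its rank $N$ grows like $p^{3g-3}$, it is defined over the $p$-th cyclotomic field, and it preserves a Hermitian form.

Let $\ell$ be a prime that is a primitive root modulo $p$. Put $E=\Q_\ell(\mu_p)$, and let $E^+$ be its subfield of index two. The $\ell$-adic completion of $\V$ descends to a number field (Lemma \ref{lem:descent}). A curve $C$ of genus $g$ over $\Qb$ therefore has a representation
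$$\rho_C:\Gal(\Qb/K)\longrightarrow \PU_N(E^+)$$
for every sufficiently large number field $K$.

\medskip
{\bf Question}. \emph{For which curves does $\rho_C$ have open image, and to what extent does $\rho_C$ determine $C$?}
\medskip

Our answer is the following.

\medskip
{\bf Main Theorem}. \emph{Let $g\geq 2$, and let $p$ be a prime that is sufficiently large in terms of $g$. There is a proper closed subset $Z\subset M_g$, defined over $\Q$, with the following property. Let $\ell$ be a prime that is a primitive root modulo $p$, and let $D\geq1$. Let $\mathcal S$ be the set of curves in $(M_g\setminus Z)(\Qb)$ whose field of moduli has local degree at most $D$ at every place above $\ell$. Then:}
\begin{enumerate}
\item \emph{the image of $\rho_C$ is open in $\PU_N(E^+)$ for all but finitely many $C\in\mathcal S$;}
\item \emph{for any $C$, there are only finitely many $C'\in\mathcal S$ such that $\rho_{C'}$ and $\rho_C$ are isomorphic on an open subgroup.}
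\end{enumerate}
\medskip

There is no hypothesis on the reduction of $C$ at any prime. The set $\mathcal S$ contains all points of $M_g\setminus Z$ of degree at most $D$, so it is Zariski dense for large $D$. It also contains points of unbounded degree. For example, the theorem applies to the curves over the compositum of all number fields of a given degree, and to those over the field of all totally $\ell$-adic numbers. Schur--Weyl duality turns (1) into a description of Tate classes.

\begin{corollary}
For all but finitely many $C\in\mathcal S$ the following holds for every $m$. The Galois representation $\End(\V_C^{\otimes m})$ is semisimple, and its vectors fixed by an open subgroup are spanned by the permutations of the factors.
\end{corollary}

\paragraph{\bf The obstacle in higher dimension} The proof in \cite{CT} passes to covers of the base of large gonality and applies Faltings' theorems to them. These theorems do not apply to covers of $M_g$ in any known way. We use instead a property of $\V$ that the first cohomology does not have. Dehn twists act on $\V$ with order $p$, and so the Hodge--Tate weights of $\rho_C$ depend on an embedding of $\Q(\mu_p)$. Since $\ell$ is inert in this field, a single Frobenius module carries many Hodge filtrations of different shapes.

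\paragraph{\bf Main ideas}
\begin{itemize}
\item The Hodge--Tate weights are computed at a maximally degenerate curve (Theorem \ref{thm:weights}). We add two \emph{parabolic} points and slide one of them along the dual graph. Each step involves only Gauss's hypergeometric equation.
\item The graded Higgs bundle of a de Rham local system with dense monodromy is stable (Lemma \ref{lem:stable}). It follows that filtrations of different widths vary independently of each other.
\item A drop in the Galois image puts many of these filtrations in special position at once. This condition has large codimension, and the Ax--Schanuel theorem gives finiteness.
\item The local system $\V$ extends over a compact orbifold. This is why no integrality hypothesis is needed.
\end{itemize}

\paragraph{\bf Earlier work} The method of $\ell$-adic period maps is due to Lawrence and Venkatesh \cite{LV}. So are the use of long Frobenius orbits and the use of purity to constrain a subrepresentation; see also Lawrence--Sawin \cite{LS}. Betts and Stix \cite{BS} removed the hypothesis of good reduction at $\ell$ by means of Shimizu's theorem \cite{Shimizu}. Baldi, Klingler and Ullmo \cite{BKU2} observed that their work on Hodge loci improves the conclusions of this method. The papers \cite{LV,LS,BKU2} concern integral points. For the density of Hodge generic algebraic points, see \cite{BBU}.

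Godfard \cite{G1,G2} constructed complex Hodge structures on $\V$ and computed their Hodge numbers; the Fibonacci case was studied by Deroin and Eynard \cite{DE}. Theorem \ref{thm:weights} is the $\ell$-adic counterpart of Godfard's computation. Our use of Ocneanu rigidity follows \cite{G3}. A geometric origin for conformal blocks is given in \cite[Cor.\ 19.9]{BFS} (see also \cite{BF}), but we do not need it.

\paragraph{\bf Outlook} Conjectures of Zilber--Pink type suggest that (1) holds with no bound on local degrees. We do not prove this. Nor do we bound the index of the image, determine $Z$, or make the bound on $p$ explicit. Some exceptional set is necessary, because an automorphism of $C$ that acts nontrivially on $\V_C$ makes the image smaller. For other groups $G$, an analog of Theorem \ref{thm:weights} would be the first thing required.

\paragraph{\bf Organization} Section \ref{sec:period} proves a finiteness criterion for a general local system. Section \ref{sec:blocks} constructs $\rho_C$ and treats four points on the projective line. Section \ref{sec:slide} computes the weights and studies their distribution. The Main Theorem is proved in Section \ref{sec:proof}, using the estimates of Appendix \ref{sec:codim}.

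Throughout, $\Qb\subset\C$, and an \emph{embedding} means a homomorphism $\iota:\Qb\to\Ql$. We write $\bar\iota$ for its composite with complex conjugation. We fix a lift $\Fr\in\Gal(\Ql/\Q_\ell)$ of Frobenius. A \emph{Galois representation} is a continuous representation over $\Ql$ of an open subgroup of $\Gal(\Qb/\Q)$, and we shrink this subgroup freely.

\section{$\ell$-adic period maps following Lawrence--Venkatesh}\label{sec:period}

Let $Y$ be a smooth, projective, geometrically connected variety of dimension $d$ over a number field $K$. Let $\Lb$ be a $\Ql$-local system on $Y$ of rank $N\geq2$ with trivial determinant. A morphism $X\to Y$ from a normal irreducible variety over an algebraically closed field is called \emph{generic} if $\pi_1(X)$ has Zariski dense image in $\SL_N$. A subvariety is generic if its normalization is. We assume that $Y_{\Qb}$ is generic.

\subsection{Weights}
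By Petrov \cite[Thm.\ 1]{Petrov}, for each place $v\mid\ell$ there is a character $\chi_v$ of $\Gal(\overline K_v/K_v)$ such that $\Lb\otimes\chi_v$ is de Rham on $Y_{K_v}$. The functor $D_{\rm dR}$ of \cite{Scholze,LZ} and GAGA then give a bundle $\Dc$ of rank $N$ on $Y\times_\Q\Ql$. It has a flat connection, trivial on the determinant, and a filtration satisfying Griffiths transversality. The components of $Y\times_\Q\Ql$ are indexed by the maps $K\to\Ql$. The \emph{weights of $\Lb$ at $\iota$} are the $N$ jumps of the filtration on the component of $\iota|_K$, shifted so that their sum is zero.

\begin{definition}
The \emph{width} of a multiset $a_1,\dots,a_N$ of real numbers is $R=\max a_i-\min a_i$. The multiset is \emph{$c$-balanced} if $R>0$ and $\sum_{i,j}|a_i-a_j|\geq cN^2R$.
\end{definition}

For a Galois character $\chi$, let $\wt_\iota(\chi)$ be its Sen weight at $\iota$. We choose the sign so that, for de Rham $\chi$, it is the jump of the filtration. It is additive in $\chi$.

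\begin{lemma}\label{lem:pure}
Let $y\in Y(\Qb)$, and let $W\subset\Lb_y$ be a Galois subrepresentation. For every $\iota$, the number $\wt_\iota(\det W)$ is rational, and $\wt_{\bar\iota}(\det W)=-\wt_\iota(\det W)$.
\end{lemma}

\begin{proof}
At a place above $v$ we have
$$(\det W)^{N}=\det(W\otimes\chi_v)^N\otimes\det(\Lb_y\otimes\chi_v)^{-\dim W},$$
which is de Rham. So $(\det W)^N$ comes from an algebraic Hecke character \cite[Ch.\ III]{Serre}, and the sum of its weights at $\iota$ and $\bar\iota$ is its Frobenius weight. By \cite[Thm.\ 2]{Petrov}, $\Lb$ extends to a model of $Y$ over a ring of $S$-integers. It is irreducible on almost all closed fibers and has trivial determinant. It is therefore pure of weight zero on these fibers \cite{Lafforgue,Deligne}.
\end{proof}

\subsection{Frobenius and parallel transport}
Let $k\subset\Ql$ be a finite Galois extension of $\Q_\ell$. Write $Y(k)$ for the $k$-points of $Y$ as a $\Q$-scheme, so that $\Fr$ acts on $Y(k)$. Let $z\in Y(k)$ lie over the place $v$. Fontaine's module $D_{\rm pst}(\Lb_z\otimes\chi_v)$ is free over $\Q_\ell^{\rm nr}\otimes\Ql$. Its specialization along $\Fr^i:\Q_\ell^{\rm nr}\to\Ql$ is the fiber $\Dc_{\Fr^iz}$. Hence the $i$-th power of its Frobenius induces a linear isomorphism
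$$\varphi_z^i:\Dc_{\Fr^iz}\longrightarrow\Dc_z .$$
These maps respect tensor constructions, and also subrepresentations of open subgroups of $\Gal(\Ql/k)$. They need not respect the filtrations.

\begin{theorem}[Shimizu \cite{Shimizu}; see \cite{Betts} and {\cite[Sec.\ 3]{BS}}]\label{thm:shimizu}
Consider a de Rham local system on a closed polydisc $U$ over $k$ whose flat bundle has a basis of horizontal sections. Parallel transport between two points of $U(k)$ is induced by a unique isomorphism between the modules $D_{\rm pst}$ of the two stalks, and this isomorphism commutes with Frobenius.
\end{theorem}

The compact set $Y(k)$ is covered by finitely many such polydiscs. Fix one of them, $U$, with a point $z_0\in U(k)$, and put $\Delta=\Dc_{z_0}$. For $z\in U(k)$, carry the filtration of $\Dc_{\Fr^iz}$ to $\Dc_z$ by $\varphi^i_z$, and then to $\Delta$ by parallel transport. This gives a point $\Phi_i(z)$ of a flag variety $\Fc_i$ of $\Delta$. By Theorem \ref{thm:shimizu} we may instead transport first along $\Fr^iU$ and then apply $\varphi^i_{z_0}$. Thus
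\begin{equation}\label{eq:analytic}
\Phi_i(z)=\Psi_i(\Fr^iz),
\end{equation}
where $\Psi_i$ is the rigid analytic period map of $\Dc$ on $\Fr^iU$. For a finite set $J$ of exponents, put $\Phi=(\Phi_i)_{i\in J}$ and $\Fc=\prod_{i\in J}\Fc_i$.

\subsection{Independence of the filtrations}
We do not know that $\Dc$ underlies a complex variation of Hodge structure. The next lemma is a substitute.

\begin{lemma}\label{lem:stable}
Let $X\to Y\times_\Q\Ql$ be a generic morphism from a smooth projective curve. Then the Higgs bundle $(\gr\Dc|_X,\theta)$ is stable, and $\Dc|_X$ has differential Galois group $\SL_N$.
\end{lemma}

\begin{proof}
Let $\mathsf S$ be a Schur functor giving a nontrivial irreducible representation of $\SL_N$. We claim that no line bundle $M$ of degree $\geq0$ has a nonzero map to $\gr\mathsf S(\Dc)|_X$ whose image is killed by $\theta$.

Suppose there is one. After passing to a subsheaf we may assume that $\deg M=0$. We work on the pro-\'etale site of $X_{\C_\ell}$. By the graded comparison isomorphism, the sections of $\gr\mathsf S(\Dc)$ killed by $\theta$ are sections of $\mathsf S(\Lb)\otimes\widehat{\mathcal O}$ \cite{Scholze}, \cite[Secs.\ 2--3]{LZ}. We obtain a nonzero map $M\otimes\widehat{\mathcal O}\to\mathsf S(\Lb)\otimes\widehat{\mathcal O}$. On the universal pro-finite-\'etale cover of $X_{\C_\ell}$, every line bundle of degree zero becomes trivial and all global functions are constant \cite{DW,Heuer}. Taking sections on this cover, we find a $\pi_1(X)$-stable line in a stalk of $\mathsf S(\Lb)\otimes\C_\ell$. This contradicts genericity and proves the claim.

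Suppose that $\gr\Dc|_X$ has a $\theta$-stable subbundle of rank $0<m<N$ and degree $\geq0$. Its determinant is killed by $\theta$, because $\theta$ is nilpotent. This contradicts the claim for $\mathsf S=\bigwedge^m$.

If the differential Galois group is a proper subgroup of $\SL_N$, then by Chevalley's theorem some $\mathsf S(\Dc)|_X$ has a horizontal line subbundle $M$. It has degree zero. Let $i$ be maximal with $M\subset\Fil^i$. Then $M\to\gr^i$ is nonzero and killed by $\theta$, which is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:independent}
Let $f_1,\dots,f_r:X\to Y\times_\Q\Ql$ be generic morphisms from a smooth projective curve. If the filtrations of the $f_a^*\Dc$ have distinct widths, then $\bigoplus_a f_a^*\Dc$ has differential Galois group $\SL_N^r$.
\end{lemma}

\begin{proof}
The group surjects onto each factor by Lemma \ref{lem:stable}. Suppose it is a proper subgroup. By the Goursat--Kolchin--Ribet lemma there are $a\neq b$ such that, up to a flat line bundle, $f_a^*\Dc$ is isomorphic to $f_b^*\Dc$ or to its dual. One flat bundle then has two transversal filtrations $F$ and $F'$, of different widths, with stable graded Higgs bundles. Following Simpson \cite{Simpson}, choose $n$ maximal such that $F^i\subset F'^{\,i+n}$ for all $i$. The induced map $\gr_F\to\gr_{F'}$ is a nonzero map of stable Higgs bundles of degree zero, hence an isomorphism. So the widths agree, a contradiction.
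\end{proof}

\subsection{Unlikely values of the period map}
We use the following case of the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite[Thm.\ A]{BCFN}. Let $P\to T$ be a flat algebraic principal $H$-bundle on a smooth complex variety, where $H$ is semisimple and is the differential Galois group. Let $P'\subset P$ be an algebraic subvariety, and let $A$ be an irreducible component of its intersection with a horizontal leaf. If $\dim P'<\dim A+\dim H$, then the image of $A$ is not Zariski dense in $T$.

\begin{theorem}[{\sc Finiteness criterion}]\label{thm:criterion}
Suppose that the widths of $\Dc$ on the polydiscs $\Fr^iU$, $i\in J$, are distinct. Let $\Bc\subset\Fc$ be a constructible subset of codimension at least $|J|\,d$. Then every infinite set $\Sigma\subset U(k)$ with $\Phi(\Sigma)\subset\Bc$ has an infinite subset whose Zariski closure is irreducible and not generic.
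\end{theorem}

\begin{proof}
We may assume that $\Bc$ is closed. Consider the points $(\Fr^iz)_{i\in J}$, $z\in\Sigma$, of the affinoid $\prod_i\Fr^iU$. The smallest closed analytic subset containing them has finitely many irreducible components. Let $A$ be a component containing infinitely many of these points, and discard the others. Then $\dim A\geq1$. By \eqref{eq:analytic}, the map $\Psi=\prod\Psi_i$ sends $A$ into $\Bc$.

The Zariski closure $T$ of $A$ in $(Y\times_\Q\Ql)^J$ is irreducible, of dimension at most $|J|\,d$. Its $i$-th projection is $\Fr^iX$, where $X$ is the Zariski closure of $\Sigma$. Suppose that $X$ is generic. Then so is each $\Fr^iX$. Take a general complete intersection curve in a resolution of $T$. By the Lefschetz theorem, all its projections are generic. So Lemma \ref{lem:independent} shows that, on the smooth locus of $T$, the sum of the pullbacks of $\Dc$ has differential Galois group $H=\SL_N^J$.

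Let $P$ be the corresponding $H$-bundle of frames. Reading the filtrations in a frame defines an $H$-equivariant map $P\to\Fc$. The preimage $P'$ of $\Bc$ therefore has dimension at most $\dim T+\dim H-|J|\,d\leq\dim H$.

Choose $a\in A$ in the smooth locus of $T$, and an isomorphism $\Ql\cong\C$. The Taylor series of $\Psi|_T$ at $a$ is determined by an algebraic connection, so it also defines a complex analytic germ. By Ax--Schanuel, no component of the preimage of $\Bc$ under this germ is Zariski dense in $T$. Hence some nonzero regular function on $T$ near $a$ lies in the ideal of $\Psi^{-1}(\Bc)$ in $\widehat{\mathcal O}_{T,a}$. This function vanishes on the formal completion of $A$ at $a$, and so on $A$ (cf.\ \cite[Lemma 9.3]{LV}). This contradicts the definition of $T$.
\end{proof}

\section{Towards Galois representations on conformal blocks}\label{sec:blocks}

\subsection{The local systems}
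Let $p\geq7$ be prime, let $\ell$ be a primitive root modulo $p$, and fix a primitive $p$-th root of unity $\xi\in\Ql$. A \emph{label} is an element of $\F_p^\times/\{\pm1\}$. The label of an integer $0<x<p$ stands for the representation of $\SL_2$ of dimension $x$. Three labels are \emph{admissible} if
\begin{equation}\label{eq:admissible}
|x-y|<z<\min(x+y,\ 2p-x-y)
\end{equation}
for representatives $x,y,z$ in $(0,p)$ with odd sum. The choice of such representatives does not matter.

The $\mathsf{SO}_3$ modular functor \cite{BHMV,BK} gives projective representations $\V_g(x_1,\dots,x_n)$ of the pure mapping class groups. We write $\V$ for the one with $n=0$ in the given genus $g\geq2$. We use the following facts.
\begin{enumerate}
\item[(F1)] Cutting along a multicurve decomposes the space into a sum, over labelings of the multicurve, of tensor products of the spaces of the pieces. The space $\V_0(x,y,z)$ is a line if the labels are admissible, and is zero otherwise. Points with label $1$ may be forgotten.
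\item[(F2)] A Dehn twist acts by $\xi^{x^2-1}$ on the summand where its curve has label $x$.
\item[(F3)] The representations are integral at $\ell$. The projective representation $\V$ is defined over $\Q(\xi)$, and preserves a Hermitian form and a $\Z[\xi]$-lattice \cite{GM}.
\item[(F4)] The image of $\V$ is Zariski dense in $\PGL_N$ \cite{LW}.
\end{enumerate}

Let $\Mf_{g,n}$ be the smooth proper stack over $\Q$ obtained from $\overline{\mathcal M}_{g,n}$ by extracting a $p$-th root of each local branch of the boundary \cite{Chiodo}. By (F2), the representations above are projective local systems on $\Mf_{g,n}$.

A \emph{cusp} is a maximally degenerate point. A \emph{state} at a cusp is a labeling $\xb$ of the edges of its trivalent dual graph that is admissible at every vertex. The states index lines whose direct sum is the stalk. The stabilizer of the cusp contains one copy of $\mu_p$ for each edge, generated by the Dehn twist. Since $x\mapsto\xi^{x^2}$ is injective on labels, this group acts on the lines by distinct characters. Consequently every sub-local system is spanned by states at each cusp.

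\subsection{Descent to a number field}

\begin{lemma}\label{lem:descent}
If $\V_g(x_1,\dots,x_n)$ is irreducible, then the associated projective $\Ql$-local system on $\Mf_{g,n}$ descends to a number field. Any two descents agree over a finite extension.
\end{lemma}

\begin{proof}
A modular functor is a collection of local systems on certain gerbes over the $\Mf_{g,n}$, with isomorphisms covering the gluing, forgetful and permutation maps. These stacks and maps are defined over $\Q$ \cite[Sec.\ 2]{G3}. Our local systems are \'etale by (F3). Pulling them back by an element of $\Gal(\Qb/\Q)$ therefore gives another modular functor with coefficients in $\Ql\cong\C$.

A modular functor is determined by its central charge and its modular category; see \cite{BK,EP} and \cite[Sec.\ 2]{G3}. By Ocneanu rigidity \cite{ENO} there are only countably many of these. So the isomorphism class of our local system has a countable Galois orbit. Its stabilizer is closed, because the class is determined by traces. By Baire's theorem the stabilizer is open. Over its fixed field, each element of the arithmetic fundamental group has an intertwining operator, unique up to a scalar. These operators give the descent.

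An irreducible projective representation has finite centralizer. Two descents differ by a continuous cocycle with values in this finite group, so they agree on an open subgroup.
\end{proof}

The uniqueness holds for any irreducible projective local system, and we shall use it on boundary strata. For $\V$, the arithmetic monodromy normalizes a Zariski dense subgroup of $\PU_N(E^+)$, and so it lies in $\PU_N(E^+)$. The stalk at $C$ is the representation $\rho_C$ of the introduction.

At a cusp, the Galois action normalizes the finite stabilizer. An open subgroup thus acts on the lines of the states by characters $\chi_\xb$, defined up to a common factor. For fixed $\iota$, let $h(\xb)$ be the average of $\wt_\iota(\chi_\xb/\chi_{\xb'})$ over all states $\xb'$ at that cusp.

\subsection{Four points on the line}
For $s\in\F_p^\times$ and $u\in\F_p^\times$, put $\beta_s(u)=\{su/p\}-\frac12$, where the braces denote the fractional part. Put $\beta_s(0)=0$. The function $\beta_s$ is odd.

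Consider $\V_0(x,y,z,2)$, with representatives $x,y,z\in\F_p^\times$. There are three cusps. At the \emph{$z$-cusp}, the points labeled $z$ and $2$ lie on the same component, and the label of the node has the form $z+\epsilon$ with $\epsilon=\pm1$. Inspection of \eqref{eq:admissible} leaves two possibilities for a nonzero space:
\begin{enumerate}
\item[(a)] the rank is two, and $z\pm x\pm y\neq0$ in $\F_p$ for all signs;
\item[(b)] the rank is one, and there are representatives in $(0,p)$ with $x+y+z=p$. For these, the state at each cusp has $\epsilon=1$.
\end{enumerate}

\begin{lemma}\label{lem:gauss}
There is a surjection $\iota\mapsto s(\iota)$ from embeddings to $\F_p^\times$, with
$$s(\bar\iota)=-s(\iota),\qquad s(\Fr\circ\iota)=s(\iota)/\ell ,$$
such that the following holds. In case {\rm(a)} the local system is irreducible, and at the $z$-cusp
\begin{equation}\label{eq:gauss}
h(z+1)-h(z-1)=\delta_z:=\sum_{\pm,\pm}\beta_{s}(z\pm x\pm y)-2\beta_{s}(2z),\qquad s=s(\iota).
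\end{equation}
\end{lemma}

\begin{proof}
By (F2), the eigenvalues of the twist on the states $z+1$ and $z-1$ have ratio $\xi^{4z}$. Rescale the three twists by $p$-th roots of unity so that they lie in $\SL_2$. By the lantern relation their product is a scalar of order dividing $p$, hence the identity. Their eigenvalues are $\xi^{\pm2x}$, $\xi^{\pm2y}$ and $\xi^{\pm2z}$. Since $z\pm x\pm y\neq0$, they have no common eigenvector. An irreducible triple of this kind is determined up to conjugacy by its three traces.

Now consider the cyclic covers $w^p=\prod_{i=0}^3(t-t_i)^{m_i}$ with
$$m_0=x+y+z,\quad m_1=x-y-z,\quad m_2=y-x-z,\quad m_3=z-x-y,$$
where $t_0,\dots,t_3$ are the points labeled $2,x,y,z$. At the $z$-cusp the cover degenerates to two Fermat quotient curves meeting in one point. Their exponents are $(m_0,m_3,-2z)$ and $(m_1,m_2,2z)$. For a nontrivial character $\psi$ of $\mu_p(\Qb)$, the $\psi$-part of the first cohomology is thus a projective local system of rank two on $\Mf_{0,4}$. Its stalk at the $z$-cusp is the sum of two lines $U_+$ and $U_-$, one from each component, in the order above.

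The twist moves one component relative to the other by the deck transformation attached to the vanishing loop. So its eigenvalues on $U_+$ and $U_-$ have ratio $\psi(e^{2\pi i/p})^{\pm2z}$, with a sign that depends only on conventions. Fix $\psi$, independently of $x,y,z$, so that this ratio is $\xi^{4z}$. By the first paragraph, the projective local system is $\V_0(x,y,z,2)$, and $U_\pm$ is the line of $z\pm1$. By Lemma \ref{lem:descent} the identification is Galois equivariant.

By the Chevalley--Weil formula, the $\psi$-part of $H^1$ of the Fermat quotient with exponents $(a,b,c)$ has weight $\frac12+\beta_s(a)+\beta_s(b)+\beta_s(c)$ at $\iota$. Here $s=s(\iota)$ is defined by $\psi=(\iota|_{\mu_p})^{\pm s}$, again with a fixed sign. Subtracting the weights of $U_+$ and $U_-$ gives \eqref{eq:gauss}.
\end{proof}

\section{Sliding a parabolic point}\label{sec:slide}

Fix $s\in\F_p^\times$ and write $\beta=\beta_s$. Since $\beta$ has sum zero, there is a unique function $T:\F_p\to\Q$ with
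$$T(u+1)-T(u-1)=\beta(u),\qquad T(1)=0 .$$
It is even, because $\beta$ is odd. Define functions of labels by
$$Q(x,y,z)=\sum_{\pm,\pm}T(z\pm x\pm y),\qquad P(x)=T(2x+1)+T(2x-1).$$
The function $Q$ is symmetric, and $Q(x,x,1)=P(x)$. For a state $\xb$ put
\begin{equation}\label{eq:H}
H_s(\xb)=\sum_{\text{vertices }v}Q(\xb_v)-\sum_{\text{edges }e}P(x_e).
\end{equation}
Here $\xb_v$ is the triple of labels at $v$, and marked points do not count as edges.

\begin{theorem}\label{thm:weights}
For any two states $\xb,\xb'$ of $\V$ at a cusp of $\Mf_{g,0}$, and any embedding $\iota$,
$$\wt_\iota(\chi_\xb/\chi_{\xb'})=H_{s(\iota)}(\xb)-H_{s(\iota)}(\xb').$$
\end{theorem}

The proof takes place in the parabolic local system $\mathbb W=\V_g(2,2)$. There any two states can be joined by steps covered by Lemma \ref{lem:gauss}.

\subsection{Reduction to two parabolic points}
Let $\Gamma$ be the dual graph of the cusp. Over the divisor of $\Mf_{g,2}$ where the two marked points collide, $\mathbb W$ splits according to the label of the node, which is $1$ or $3$. By (F1), the summand with label $1$ is the pullback of $\V$. For each edge $e$ of $\Gamma$ this divisor contains a cusp $\Gamma_e$. Its graph has a \emph{stem} attached to the middle of $e$, with both marked points at the other end of the stem.

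The states of $\Gamma$ correspond to the states of $\Gamma_e$ with stem label $1$. Since $Q(x,x,1)=P(x)$, this correspondence changes $H_s$ by a constant.

Consider a one-dimensional stratum whose moving component is rational and carries the first marked point. Its three cusps differ by sliding that point across a vertex of the graph. Fixing the labels of the nodes that persist along the stratum singles out a summand of $\mathbb W$ of the form $\V_0(x,y,z,2)$. We call this summand a \emph{block}. A \emph{move} replaces a state in a block by another state in the same block, at any of the three cusps.

\begin{lemma}\label{lem:slide}
\begin{enumerate}
\item Every state of $\Gamma_e$ is joined by moves to a state of $\Gamma_e$ with stem label $1$.
\item Write the labels of $\Gamma$ as odd integers in $(0,p)$. Every state of $\Gamma$ with $x_e>1$, viewed at $\Gamma_e$, is joined by moves to a state of $\Gamma$, viewed at $\Gamma_e$, whose labels have smaller sum.
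\end{enumerate}
\end{lemma}

\begin{proof}
Use odd representatives on all edges. Draw $x-1$ strands along an edge labeled $x$, and one strand from each marked point. Condition \eqref{eq:admissible} says two things about a vertex: the strand ends there can be paired, each with an end on a different half-edge; and there are at most $2p-4$ of them. Choose such pairings. We obtain some closed curves and one arc joining the marked points.

Retract the arc from its first endpoint, carrying the first marked point along. Passing one vertex changes only the edge that is contracted in the corresponding stratum. The new labeling is admissible: the pairings persist, the number of ends at the old vertices does not increase, and at the moving vertex it is at most $2(p-3)$. So each passage is a move. At the end the two marked points are adjacent on an empty stem, and only the closed curves remain in $\Gamma$. This proves (1).

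For (2), the stem is empty, and some closed curve passes through its foot. Cut that curve there. Join one loose end to the second marked point, and move the first marked point onto $e$ to take up the other loose end. This is a move. Retracting the new arc as before deletes the closed curve.
\end{proof}

\begin{corollary}
The local system $\mathbb W$ is irreducible.
\end{corollary}

\begin{proof}
Blocks are irreducible by Lemma \ref{lem:gauss}, so the set of states in a sub-local system is closed under moves. By Lemma \ref{lem:slide}(1), a nonzero sub-local system meets the pullback of $\V$ on the collision divisor. By (F4) it contains this pullback. By Lemma \ref{lem:slide}(1) again, it contains all states of $\Gamma_e$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weights}}
By Lemma \ref{lem:descent}, $\mathbb W$ descends to a number field, compatibly with $\V$ and with the blocks. Fix $\iota$, and let $s=s(\iota)$. By Lemma \ref{lem:slide}(2) and induction on the sum of the labels, it suffices to show that $h-H_s$ is constant on the states of each block $\mathbb B\subset\mathbb W$.

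First, the average of $h$ over the states of $\mathbb B$ is the same at its three cusps. Indeed, it is a fixed multiple of the weight of
$$(\det\mathbb B)^{\rk\mathbb W}\otimes(\det\mathbb W)^{-\rk\mathbb B}.$$
This is a local system of rank one on the stratum. The geometric fundamental group of the stratum has finite abelianization, so a power of this local system is pulled back from the ground field.

Next, write $\mathbb B=\V_0(x,y,z,2)$. The terms of \eqref{eq:H} that depend on the state $z+\epsilon$ at the $z$-cusp are
$$Q(x,y,z+\epsilon)+Q(z,2,z+\epsilon)-P(z+\epsilon).$$
From the definitions,
\begin{align*}
Q(x,y,z+\epsilon)&=\tfrac12\sum_{\pm,\pm,\pm}T(z\pm x\pm y\pm1)+\tfrac\epsilon2\sum_{\pm,\pm}\beta(z\pm x\pm y),\\
Q(z,2,z+\epsilon)-P(z+\epsilon)&=T(2z-\epsilon)-T(2z+\epsilon)+T(3)=T(3)-\epsilon\beta(2z).
\end{align*}
Therefore $H_s=M+\frac\epsilon2\delta_z$ on this state, where $M$ is the same for all three cusps.

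In case (a), the average of $H_s$ at each cusp is $M$. By \eqref{eq:gauss}, the functions $h$ and $H_s$ have the same difference between the two states at each cusp. So $h-H_s$ is constant.

In case (b) we have $\epsilon=1$ and $x+y+z=0$ in $\F_p$. Then $\delta_z=-\beta(2x)-\beta(2y)-\beta(2z)$, which is symmetric in $x,y,z$. So $h$ and $H_s$ are both constant. \qed

\begin{remark}\label{rem:complex}
Godfard \cite{G2} proves that all Galois conjugates of our local systems carry polarized complex variations of Hodge structure. The proof above also computes their Hodge types. The line of a state has a single type, because the stabilizer of the cusp preserves the Hodge decomposition. A block is a subvariation, so its average type is constant. A block of rank two is irreducible, so up to a shift its Hodge structure is that of the cyclic covers. Hence the Hodge types of a conjugate of $\V$ are the values of some $H_s$, up to a shift, and every $s$ occurs.
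\end{remark}

\subsection{Distribution of the weights}
The Hodge--Tate weights are constant on $\Mf_{g,0}$ (see Section \ref{sec:setup}). So the multiset of values of $H_s$ is independent of the cusp, up to a shift. Let $R_s$ be its width. Note that $H_{-s}=-H_s$.

\begin{proposition}\label{prop:balanced}
There is a constant $0<c\leq1$, depending only on $g$, with the following property. For every $r$ and all sufficiently large $p$, there are $2r$ elements $s\in\F_p^\times$ for which $H_s$ is $c$-balanced and the widths $R_s$ are distinct and at least $3$. Moreover $N\to\infty$ as $p\to\infty$.
\end{proposition}

\begin{proof}
Choose $\Gamma$ without loops. The states are the points with odd integer coordinates in $p\Pi$. Here $\Pi\subset(0,1)^{3g-3}$ is the nonempty open polytope cut out at each vertex by the strict triangle inequalities and by $t_1+t_2+t_3<2$. Thus $N\to\infty$, and the points $\xb/p$ equidistribute in $\Pi$.

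Fix an integer $j\geq1$, and take $s=j/2\in\F_p$. Let $b$ be the periodic second Bernoulli function. For odd integers $u$ with $|u|\leq 3p$, comparing a sum with an integral gives
\begin{equation}\label{eq:T}
T(u)=\sum_{0<i<|u|/2}\beta(2i)=\frac p{2j}\Bigl(b\Bigl(\frac{ju}{2p}\Bigr)-b(0)\Bigr)+O_j(1).
\end{equation}
Hence $H_s(\xb)=\frac p{2j}f(j\xb/p)+O_{j,g}(1)$ up to a term independent of $\xb$, where
$$f(t)=\sum_v\sum_{\pm,\pm}b\Bigl(\frac{t_{v,1}\pm t_{v,2}\pm t_{v,3}}2\Bigr)-2\sum_eb(t_e).$$
This is a continuous function on the torus $(\R/2\Z)^{3g-3}$, and it does not depend on $j$. It is not constant. Indeed, all Fourier coefficients of $b$ at nonzero frequencies are positive, so a frequency involving three edges cannot cancel. Let $\omega>0$ be the oscillation of $f$, and let $\mu>0$ be the mean of $|f(t)-f(t')|$ over pairs of points of the torus.

As $j\to\infty$, the polytope $j\Pi$ covers the torus and equidistributes in it. So for each sufficiently large fixed $j$,
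$$\lim_{p\to\infty}\frac{2j}pR_s=\omega,\qquad
\lim_{p\to\infty}\frac{2j}{pN^2}\sum_{\xb,\xb'}|H_s(\xb)-H_s(\xb')|>\frac\mu2 .$$
Take $c=\mu/(2\omega)$, and use $2r$ such values of $j$.
\end{proof}

\begin{lemma}\label{lem:primitive}
If $a\in\F_p^\times$ satisfies $R_{as}=R_s$ for all $s$, then $a=\pm1$.
\end{lemma}

\begin{proof}
Let $s=j/2$ with $1\leq j\leq(p-1)/2$. For $j=1$ and odd $|u|<2p$, the sum in \eqref{eq:T} equals $(u^2-1)/8p-(|u|-1)/4$. Up to constants, this gives $P(x)=x^2/p-x$, and $Q(x,y,z)=\frac12(P(x)+P(y)+P(z))$ on admissible triples of odd integers. Hence $R_{1/2}=0$.

Now take a graph with a loop. Give the loop a label $x\neq\pm1$, and give all other edges the label $3$. Up to a constant, $H_s$ equals
$$Q(x,x,3)-P(x)=\beta(2x+2)-\beta(2x-2)+2T(3).$$
Let $y\in(0,p)$ represent $jx$. The difference of the two values of $\beta$ is $2j/p$ if $j<y<p-j$, and is $2j/p-1$ if $0<y<j$. Both cases occur when $2\leq j\leq(p-3)/2$, so $R_{j/2}\neq0$ for these $j$.

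It follows that the subgroup of $\F_p^\times/\{\pm1\}$ generated by $a$ lies in $\{1,1/2\}$. If it were nontrivial, we would have $4\equiv\pm1\pmod p$, which is impossible for $p\geq7$.
\end{proof}

\section{The open image theorem}\label{sec:proof}

Let $d=3g-3$, let $c$ be as in Proposition \ref{prop:balanced}, and fix an integer $r\geq16/c^2$. From now on $p$ is so large that the proposition applies and $N\geq\max(60,\,1+8d/c)$. The $2r$ elements $s$ that it provides are distinct modulo $\pm1$, since their widths differ. We call them and their negatives \emph{preferred}.

\subsection{The exceptional locus}

\begin{proposition}\label{prop:Z}
There is a proper closed subset $Z\subset M_g$, defined over $\Q$, with the following property. On the normalization of every irreducible subvariety $X\not\subset Z$ of positive dimension over $\Qb$, the monodromy of $\V$ is Zariski dense in $\PGL_N$.
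\end{proposition}

\begin{proof}
Regard $\mathfrak{sl}(\V)$ as a local system $\mathbb H$ of vector spaces over $\Q$. It has a lattice by (F3). Its complexification is the sum of the $\mathfrak{sl}(\V^\sigma)$ over the conjugates $\V^\sigma$. Godfard's Hodge structure on each $\V^\sigma$ is unique up to a shift, by irreducibility. These structures therefore make $\mathbb H$ a polarizable integral variation of Hodge structure of weight zero on $\Mf_{g,0}$, compatible with the $\Q(\xi)$-linear bracket.

By (F4) and Goursat's lemma, the connected algebraic monodromy group $\mathbf G$ of $\mathbb H$ is, over $\C$, a product of diagonally embedded copies of $\PGL_N$ in $\prod_\sigma\PGL(\V^\sigma)$. It is $\Q$-simple, because the Galois group permutes the $\sigma$ transitively. It is also the identity component of its normalizer in this product. By Andr\'e's normality theorem \cite{Andre}, it is then the generic Mumford--Tate group. By Remark \ref{rem:complex} and Proposition \ref{prop:balanced}, its Lie algebra has a Hodge component of type $(m,-m)$ with $m\geq3$.

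Under these conditions, \cite[Thm.\ 1.5]{BKU} says that the strict special subvarieties on which the period map is nonconstant lie in a proper closed subset $Z'\subset M_{g,\C}$. (We apply that theorem on a level cover.)

The Griffiths line bundle $\bigotimes_i\det\Fil^i$ of $\mathbb H$ defines a nef class on $\overline M_g$. It has degree zero on a curve exactly when the period map is constant on that curve. The class is nonzero, since the monodromy is infinite. By \cite[Thm.\ 0.9]{GKM}, a nonzero nef class has positive degree on every curve meeting $M_g$. So the period map is nonconstant on every subvariety $X\subset M_g$ of positive dimension.

If $X\not\subset Z'$, it follows that $X$ is Hodge generic. By \cite{Andre} its connected monodromy group is a nontrivial normal subgroup of $\mathbf G$, hence all of $\mathbf G$. Let $Z$ be the union of the Galois conjugates of the Zariski closure of $Z'\cap M_g(\Qb)$.
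\end{proof}

\subsection{Passing to a projective variety}\label{sec:setup}
Choose a smooth, projective, geometrically connected variety $Y$ over a number field, with a surjective and generically finite morphism $Y\to\Mf_{g,0}$. A small open subgroup of $\PGL_N(E)$ lifts isomorphically to $\SL_N(E)$. After replacing $Y$ by a finite \'etale cover and enlarging the field, we may therefore lift $\V$ to a local system $\Lb$ on $Y$ with trivial determinant.

By (F4), Section \ref{sec:period} applies. In particular the weights do not depend on the point of $Y$. Evaluating them over a cusp, we see that the weights of $\Lb$ at $\iota$ are the values of $H_{s(\iota)}$, up to a shift.

Lift each $C\in\mathcal S$ to a point $y\in Y(\Qb)$. By stratifying $M_g$, we can bound the degree of $y$ over the field of moduli uniformly. The local degrees of these points at $\ell$ are then bounded. Since $\Q_\ell$ has finitely many extensions of each degree, there is one finite Galois extension $k/\Q_\ell$ with $\iota(y)\in Y(k)$ for all $C\in\mathcal S$ and \emph{all} $\iota$. Cover $Y(k)$ by finitely many polydiscs $U$ as in Theorem \ref{thm:shimizu}.

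Put $n=(p-1)/2$. Because $\ell$ is a primitive root, the elements $s(\Fr^i\iota)$ with $0\leq i<n$ run exactly once through $\F_p^\times/\{\pm1\}$. We say that a set $J\subset[0,n)$ of $r$ exponents is \emph{preferred for $\iota$} if $s(\Fr^i\iota)$ is preferred for all $i\in J$. The corresponding weights are then $c$-balanced, with distinct widths.

\begin{lemma}\label{lem:finite}
For each $U$ and $J$, fix a constructible subset $\Bc_{U,J}\subset\Fc$ of codimension at least $rd$. Then there are only finitely many $C\in\mathcal S$ for which one can find $\iota$, $U$ and $J$ such that $\iota(y)\in U(k)$, the set $J$ is preferred for $\iota$, and $\Phi(\iota(y))\in\Bc_{U,J}$.
\end{lemma}

\begin{proof}
Otherwise there are infinitely many such curves, pairwise not Galois conjugate, with the same $U$ and $J$. Consider any infinite subset of the points $\iota(y)$ with irreducible Zariski closure. This closure maps onto a subvariety of $\overline M_g$ of positive dimension that meets $M_g\setminus Z$. It is therefore generic by Proposition \ref{prop:Z}. This contradicts Theorem \ref{thm:criterion}.
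\end{proof}

\subsection{The size of the image}

\begin{proposition}\label{prop:dense}
For all but finitely many $C\in\mathcal S$, the image of $\rho_C$ is Zariski dense in $\PGL_N$.
\end{proposition}

\begin{proof}
Let $G_y\subset\SL(\Lb_y)$ be the identity component of the Zariski closure of the Galois image. Suppose first that $G_y$ preserves a subspace $0\neq W\neq\Lb_y$.

Call $\iota$ \emph{good} if $s(\iota)$ is preferred and $\wt_\iota(\det W)\geq0$. The embeddings form a torsor under $\Gal(\Qb/\Q)$. Its invariant probability measure is preserved by $\iota\mapsto\bar\iota$ and by $\iota\mapsto\Fr\circ\iota$. The embeddings with $s(\iota)$ preferred have measure $2r/n$ and are stable under conjugation. By Lemma \ref{lem:pure}, the good ones have measure at least $r/n$. Hence there is an $\iota$ such that $\Fr^i\iota$ is good for at least $r$ exponents $i\in[0,n)$. Let $J$ consist of $r$ of them, and put $z=\iota(y)$.

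The subrepresentation $W$ defines a subspace of each $\Dc_{\Fr^iz}$. These subspaces correspond under the maps $\varphi^i_z$, so they define a \emph{single} subspace $W_0\subset\Delta$. For $i\in J$, goodness says that the average jump of $\Phi_i(z)$ on $W_0$ is at least its average jump on $\Delta$. Thus $\Phi(z)$ lies in the set of Lemma \ref{lem:codim}(2). By Lemma \ref{lem:finite} this happens for only finitely many $C$.

Suppose next that $G_y$ is irreducible but proper. Then it is semisimple. Choose any $\iota$ and any preferred $J$, and again put $z=\iota(y)$. The functor $D_{\rm pst}$ carries the Galois invariant tensors of $\Lb_y$ to Frobenius invariant tensors. It therefore determines one conjugate $G_0\subset\SL(\Delta)$ of $G_y$, the same for all $i$. Each $\Phi_i(z)$ comes from an exact tensor filtration on the representations of $G_0\cdot\mathbb G_m$, so it is split by a cocharacter of that group \cite[Ch.\ IV]{Saavedra}. Thus $\Phi(z)$ lies in the set of Lemma \ref{lem:codim}(3), and Lemma \ref{lem:finite} applies again.
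\end{proof}

\begin{proof}[Proof of the Main Theorem]
(1) By Proposition \ref{prop:dense}, it suffices to show that a Zariski dense image is open. Let $\mathfrak h$ be the $\Q_\ell$-Lie algebra of the image. Over $\Ql$, the Lie algebra of $\PU_N(E^+)$ becomes a product of $n$ copies of $\mathfrak{sl}_N$. They are indexed by the conjugates $\Fr^i\circ\rho_C$ with $0\leq i<n$. By density, $\mathfrak h\otimes\Ql$ surjects onto each factor.

Suppose that it is not the whole product. By Goursat's lemma, two of these conjugates are then isomorphic or dual on an open subgroup. In particular, their weights have the same width at every $\iota$. The width of $\Fr^i\circ\rho_C$ at $\iota$ equals the width of $\rho_C$ at $\Fr^{-i}\iota$, which is $R_{\ell^is(\iota)}$. So $R_{as}=R_s$ for some $a\neq\pm1$ and all $s$. This contradicts Lemma \ref{lem:primitive}.

(2) Fix $\iota$. If $\rho_{C'}\cong\rho_{C''}$ on an open subgroup, then $\Lb_{y'}\cong\Lb_{y''}$ on a smaller one, because both determinants are trivial. Suppose that $\iota(y')$ and $\iota(y'')$ lie in the same polydisc $U$. The induced isomorphism of the modules $D_{\rm pst}$ commutes with Frobenius and respects every filtration. So $\Phi(\iota(y'))$ and $\Phi(\iota(y''))$ lie in the same orbit of $\GL(\Delta)$. Now apply Lemma \ref{lem:codim}(1) and Lemma \ref{lem:finite}.
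\end{proof}

\appendix
\section{Codimension estimates}\label{sec:codim}

Let $\Delta$ have dimension $N$. Let $\Fc=\prod_{i=1}^r\Fc_i$, where each $\Fc_i$ is the variety of decreasing filtrations of $\Delta$ with a given $c$-balanced multiset of jumps. Assume that $c\leq1$, that $r\geq16/c^2$, and that $N\geq\max(60,\,1+8d/c)$.

\begin{lemma}\label{lem:codim}
Each of the following subsets of $\Fc$ has codimension at least $rd$:
\begin{enumerate}
\item an orbit of $\GL(\Delta)$;
\item the tuples for which there is a subspace $0\neq W_0\neq\Delta$ on which every filtration has average jump at least its average jump on $\Delta$;
\item the tuples for which there is a proper, connected, semisimple, irreducible subgroup $G_0\subset\SL(\Delta)$ such that every filtration is split by a cocharacter of $G_0\cdot\mathbb G_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one factor, with jumps $a_1,\dots,a_N$ and width $R$.

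(1) The factor has dimension $\#\{(i,j):a_i>a_j\}$, which is at least $cN^2/2$. So an orbit has codimension at least $rcN^2/2-N^2\geq rcN^2/4\geq rd$.

(2) Fix $W_0$ of dimension $w$, and a set $I$ of $w$ indices. The filtrations inducing the jumps $(a_i)_{i\in I}$ on $W_0$ form one orbit of the stabilizer of $W_0$. Its codimension is
$$\#\{(i,j): i\in I,\ j\notin I,\ a_i>a_j\}.$$
Let $m$ be the average of $|a_i-a_j|$ over $i\in I$ and $j\notin I$. By the triangle inequality, the average over pairs inside $I$ is at most $2m$, and so is the average over pairs outside $I$. Hence $2m\geq cR$.

By hypothesis, the average of $a_i-a_j$ over $i\in I$ and $j\notin I$ is nonnegative. So its positive part has average at least $m/2\geq cR/4$. Each term is at most $R$, so the codimension is at least $cw(N-w)/4$. Now use all $r$ factors, and let $W_0$ vary in its Grassmannian. The codimension of the set in (2) is at least
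$$\min_w\,(rc/4-1)\,w(N-w)\geq rc(N-1)/8\geq rd .$$

(3) There are finitely many conjugacy classes of subgroups $G_0$. Fix one of them, with Lie algebra $\mathfrak g_0\subset\mathfrak g=\mathfrak{sl}_N$. On a simple factor of $\mathfrak g_0$, the ratio of the Killing forms of $\mathfrak g_0$ and $\mathfrak g$ is $h^\vee/(N\nu)$. Here $h^\vee$ is the dual Coxeter number of the factor, and $\nu\geq1$ is the Dynkin index of $\Delta$.

This ratio is at most $3/4$. That is clear if $h^\vee\leq30$. Otherwise the factor is classical, and there are three cases:
\begin{itemize}
\item for $\mathfrak{so}_q$ we have $h^\vee=q-2$, $N\geq q$ and $\nu\geq2$;
\item for $\mathfrak{sp}_q$ we have $h^\vee=q/2+1$ and $N\geq q$;
\item for $\mathfrak{sl}_q$ we have $h^\vee=q$ and $N\geq2q$, because $\Delta$ is isotypic for the factor and is neither the standard representation nor its dual.
\end{itemize}

Let $x\in\mathfrak g_0$ be the traceless part of a splitting cocharacter. By the bound on the ratio and the Cauchy--Schwarz inequality, the trace of $(\ad x)^2$ on $\mathfrak g/\mathfrak g_0$ is at least
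$$\tfrac14\sum_{i,j}(a_i-a_j)^2\geq\tfrac14c^2N^2R^2 .$$
The eigenvalues of $\ad x$ on $\mathfrak g/\mathfrak g_0$ lie in $[-R,R]$ and are symmetric about zero. So at least $c^2N^2/8$ of them are negative. The number of negative eigenvalues is the codimension of the $G_0$-orbit of the filtration, and only finitely many such orbits occur. Now use all $r$ factors, and let $G_0$ vary in its conjugacy class. The codimension of the set in (3) is at least
$$rc^2N^2/8-N^2\geq rc^2N^2/16\geq rd .$$
This completes the proof.
\end{proof}

\end{document}
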